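# On Covering and Packing in Two Matroids with Additive Guarantees

Claude

*Autonomous unpublished manuscript*

## Abstract

The relaxation step of an iterative rounding algorithm usually deletes a constraint. Bansal, Khandekar, Könemann, Nagarajan and Peis showed, for spanning trees with laminar degree bounds, that it can be better to replace several constraints by their sum. We use a related step for matroid intersection and apply it to two problems of Aharoni and Berger. Both algorithms are deterministic and run in polynomial time. Their guarantees do not depend on the ranks or on the size of the ground set.

- If each of two matroids can be covered by $\chi$ independent sets, we find a cover by $\chi+O(\sqrt{\chi})$ common independent sets. The previous bounds were $2\chi$ and, on $n$ elements, $\chi+O(\chi^{4/5}\log^{1/5}n)$.
- If each of two matroids has $\beta$ disjoint bases, we find $\beta-O(\sqrt{\beta}\log^2\beta)$ disjoint common spanning sets. This determines the packing number asymptotically.

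## 1 Introduction

Iterative relaxation gives small additive errors when side constraints are imposed on a spanning tree [SL07] or on a matroid basis [KLS08]. The method depends on a counting surplus: an extreme point has many more fractional variables than tight matroid constraints. With two matroids this surplus can vanish, as it does for the half-integral matching on a long even cycle. Bansal et al. [BKKNP10] use such a cycle to show that the natural relaxation steps lose a factor of two.

The same factor appears in a basic question about two matroids: how many common independent sets are needed to cover the ground set? Let $\chi$ be the least integer such that each matroid separately can be covered by $\chi$ independent sets. For partition matroids the answer is $\chi$, by Kőnig's edge-coloring theorem. For general matroids, Aharoni and Berger [AB06] proved that $2\chi$ sets suffice, and they conjectured that $\chi+1$ do (see also [ABZ12]). They also studied the dual problem of packing sets that span both matroids.

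In this paper we handle long alternating paths and cycles by merging their constraints. For both problems this gives bounds whose ratio to the obvious bound tends to one.

**Notation.** Matroids are given by independence oracles. We write $y(S)=\sum_{e\in S}y_e$, and $\mathbf 1_A$ for the incidence vector of $A$. For a matroid $M$ on $E$ with rank function $r$, let $c(S)=r(E)-r(E\setminus S)$. The *density* and the *strength* of $y\in\mathbb R_+^E$ are

$$d_M(y)=\max_{S\neq\emptyset}\frac{y(S)}{r(S)},\qquad s_M(y)=\min_{S:\,c(S)>0}\frac{y(S)}{c(S)}.$$

We use density only for loopless matroids, and strength only for matroids of positive rank. Both are monotone and positively homogeneous. Density is subadditive and strength is superadditive. We abbreviate $d_M(\mathbf 1_A)$ to $d_M(A)$, and likewise for $s_M$.

By theorems of Edmonds (see [Sch03, Chapter 42]), $A$ is a union of $k$ independent sets if and only if $d_M(A)\le k$, and $A$ contains $k$ disjoint bases if and only if $s_M(A)\ge k$. In both cases the sets can be found in polynomial time.

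For the two input matroids $M_1,M_2$ we put $d=\max_i d_{M_i}$ and $s=\min_i s_{M_i}$. A set $A$ is *$k$-sparse* if $d(A)\le k$, and *$k$-strong* if $s(A)\ge k$. Thus the 1-sparse sets are the common independent sets, and the 1-strong sets are the common spanning sets.

### 1.1 Results, Techniques and Outline

**Covering.** Our main result is proved in Section 3.

**Theorem 1.** *Let $M_1,M_2$ be matroids on $E$, each of which can be covered by $\chi$ independent sets. A partition of $E$ into $\chi+O(\sqrt\chi)$ common independent sets can be computed in deterministic polynomial time.*

The closest earlier result is due to Arndt, Moseley, Pruhs, Swamy and Zlatin [AMPSZ26]. Their randomized algorithm uses $\chi+O(\chi^{4/5}\log^{1/5}|E|)$ sets, which is $(1+o(1))\chi$ when $\chi$ grows faster than $\log|E|$. Theorem 1 lowers the exponent to $1/2$ and removes the dependence on $|E|$. It does not reach the conjectured error of one, and we have not optimized the constants.

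**Packing.** Section 4 treats the dual problem.

**Theorem 2.** *Let $M_1,M_2$ be matroids of positive rank on $E$, each with $\beta\ge2$ disjoint bases. One can compute $\beta-O(\sqrt\beta\log^2\beta)$ disjoint common spanning sets in deterministic polynomial time.*

The two ranks may differ. To our knowledge, no bound of the form $(1-o(1))\beta$ was known for general matroids. Theorem 2 needs its own argument, because most classes of a nearly optimal cover may miss some cocircuit entirely.

**Matroid Intersection with Density Bounds.** Both results rest on the following rounding theorem, proved in Section 2. It has two *hard* matroids $H_1,H_2$, whose constraints must hold exactly. Two *soft* matroids $N_1,N_2$ play the role of degree bounds.

**Theorem 3.** *Let $H_1,H_2,N_1,N_2$ be matroids on $E$, let $k\ge1$ and $h\ge3$ be integers, and let $z$ be a rational point of*

$$P=\{x\in[0,1]^E:\ x(S)\le k\,r_{H_i}(S)\ \text{ for all } S\subseteq E,\ i=1,2\}.$$

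*Each of the following can be computed in deterministic polynomial time.*

*(a) If $N_1,N_2$ are loopless: a set $I$ with $\mathbf 1_I\in P$, and a common independent set $W$ of $H_1,H_2$, such that for $j=1,2$,*

$$d_{N_j}(E\setminus I)\ \le\ d_{N_j}(\mathbf 1_E-z)+\tfrac2h\,d_{N_j}(W)+42h.$$

*(b) If $N_1,N_2$ have positive rank: a set $I$ with $\mathbf 1_I\in P$ such that for $j=1,2$,*

$$s_{N_j}(I)\ \ge\ \left(1-\tfrac2h\right)s_{N_j}(z)-42h.$$

The algorithm splits each matroid along its tight sets, and drops a soft piece once few variables remain in it. This is the iterative refinement method of Linhares, Olver, Swamy and Zenklusen [LOSZ20]. In our setting it can stall only when the tight hard constraints form a long alternating path or cycle.

At that point we create a new constraint by merging old ones, which resembles a step of [BKKNP10]. We add up $h$ constraints along the path and lower the right-hand side of the sum by one. The merged constraint uses at most one dimension, but it forces at least two of the old constraints to be slack. This restores the counting surplus. The lost unit is spread over $h$ elements, so it adds little to any density.

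To apply Theorem 3, we give each of $q$ colors a private set of candidate elements and round all $q$ colors together. The soft matroids control what is left uncolored. The candidate sets come from a recursive call of the same procedure, with parameters chosen so that the errors form a geometric series.

### 1.2 Related Work

Covering optimally by common independent sets is hard in general [BS21]. For strongly base orderable matroids, $\chi$ sets suffice [DM76]. Berger and Guo [BG25] refined the bound $2\chi$ to the sum of the two covering numbers, and [AMPSZ26] made the bound $2\chi$ algorithmic. Rota's basis conjecture concerns a special case of the covering problem. Montgomery and Sauermann [MS25] proved its asymptotic covering and packing versions.

Removing batches of colors by rounding a uniform fractional point is also the plan of [AMPSZ26]. Their tool is the randomized rounding of Chekuri, Vondrák and Zenklusen [CVZ11], and a union bound accounts for the factor depending on $|E|$. Breaking long alternating paths at a small loss is used in [CVZ11], and earlier by Arora, Frieze and Kaplan [AFK02].

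Zenklusen [Z12] studied spanning trees with matroids as degree bounds. Bérczi, Liu, Reis and Tarnawski [BLRT26] round a basis of a single matroid under sparse weighted side constraints. Our counting argument uses fractional tokens, as in [BKN08].

## 2 Matroid Intersection with Density Bounds

In this section we prove Theorem 3. We first give the algorithm and analysis for part (a), and then the changes needed for part (b).

Let $\theta=1-2/h$ and $\lambda_j=d_{N_j}(\mathbf 1_E-z)$. The algorithm maintains the following.

- A set $F$ of *undecided* elements, initially $E$. Every other element has a fixed value $x_e\in\{0,1\}$.
- For each of the four matroids, a partition of $E$ into *blocks*. Each block $B$ carries a matroid rank function $r_B$. Initially the only block is $E$, with the given rank function. Soft blocks are *active* until they are dropped.
- A family of disjoint *segments*, initially empty. A segment is a sequence $(e_0,\dots,e_{2h})$ of distinct elements. It is *live* while all of them are undecided.
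- The set $W$ of elements that have an odd index in some segment.

The *load* of $e$ is $u_e=1-x_e$ if $e\notin W$, and $u_e=\theta(1-x_e)$ if $e\in W$. Each iteration computes an extreme point $x$ of the following system in the variables $x_e$, $e\in F$:

$$
\begin{aligned}
x(S)&\le k\,r_B(S) &&\text{for each hard block } B \text{ and } S\subseteq B,\\
u(S)&\le \lambda_j\, r_B(S) &&\text{for each active block } B \text{ of } N_j \text{ and } S\subseteq B,\\
x_{e_1}+\dots+x_{e_{2h}}&\le h-1 &&\text{for each live segment } (e_0,\dots,e_{2h}),\\
0\le x_e&\le 1 &&\text{for each } e\in F.
\end{aligned}\tag{LP}
$$

We call the constraints of the third kind *merged*. A hard block $B$ is *tight* if $x(B)=k\,r_B(B)$. The undecided values in a tight block sum to an integer.

**Definition 4.** Suppose that $0<x_e<1$ for all $e\in F$. A *link* is a tight hard block with exactly two undecided elements. Regard each link as an edge between these two elements. A *strand* is a connected component of the resulting multigraph on $F$.

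An element lies in at most one link of each hard matroid. Hence a strand is a path, possibly with a single element, or an even cycle. Its links alternate between $H_1$ and $H_2$. The two values in a link sum to one, so the values along a strand alternate between some $\alpha$ and $1-\alpha$.

While $F\ne\emptyset$, the algorithm performs the first applicable step of the following four.

1. **Fix:** If $x_e\in\{0,1\}$ for some $e\in F$, fix this value and remove $e$ from $F$.
2. **Split:** Suppose that $B$ is a hard block or an active soft block, and that its constraint for some $\emptyset\ne S\subsetneq B$ holds with equality. Replace $B$ by the block $S$, with rank function $T\mapsto r_B(T)$, and the block $B\setminus S$, with rank function $T\mapsto r_B(S\cup T)-r_B(S)$. New soft blocks are active.
3. **Drop:** If an active soft block has at most $42h$ undecided elements, make it inactive.
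4. **Merge:** Suppose that a strand has $2h+2$ consecutive elements, none of which belongs to a segment. Among them choose consecutive elements $e_0,\dots,e_{2h}$ such that those of odd index have value $\alpha\le1/2$. Make this sequence a segment, so that $e_1,e_3,\dots,e_{2h-1}$ join $W$. If $\alpha\le1/h$, also fix these $h$ elements to zero and remove them from $F$.

The output is $W$ together with $I=\{e:x_e=1\}$. We begin with the standard properties of splitting.

**Lemma 5.** *Let $B$ be split along $S$, and let $y\in\mathbb R^B$ and $\lambda\ge0$.*

*(i) If $y(T)\le\lambda r_B(T)$ for all $T\subseteq B$, with equality for $S$, then the corresponding inequalities hold in both new blocks.*

*(ii) If the inequalities hold in both new blocks, then they hold in $B$.*

**Proof.** For (i), only sets $T\subseteq B\setminus S$ need checking. For these, $y(T)=y(S\cup T)-y(S)\le\lambda(r_B(S\cup T)-r_B(S))$. For (ii), submodularity gives

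$$y(T)=y(T\cap S)+y(T\setminus S)\le\lambda\big(r_B(T\cap S)+r_B(T\cup S)-r_B(S)\big)\le\lambda r_B(T).\qquad\blacksquare$$

**Lemma 6.** *The system (LP) is feasible throughout the algorithm.*

**Proof.** Initially $z$ is feasible. The current point stays feasible under Fix and Drop, and under Split by Lemma 5(i).

For Merge, lower the value of each odd-indexed element of the new segment by $\delta=\min\{\alpha,1/h\}$. The hard constraints and the old merged constraints still hold. No load increases, because $\alpha\le 1/2$ implies

$$\theta(1-\alpha+\delta)\le(1-\alpha)-\tfrac2h(1-\alpha)+\tfrac1h\le1-\alpha.$$

If $\alpha\le1/h$, the lowered values are zero, as required, and the segment is not live. Otherwise the sum $x_{e_1}+\dots+x_{e_{2h}}$ falls from $h$ to $h-1$, so the new merged constraint holds. ∎

**Lemma 7.** *While $F\neq\emptyset$, some step is applicable.*

**Proof.** Suppose that no step applies. In particular, $0<x_e<1$ for all $e\in F$.

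Consider a pair $e_t,e_{t+1}$ of consecutive elements of a segment. When the segment was created, they were joined by a link of some $H_i$, which we call the matroid of the pair. Blocks only split and $F$ only shrinks. So the current $H_i$-blocks containing $e_t$ or $e_{t+1}$ have no undecided elements outside the pair. Call the pair *intact* if it is currently joined by an $H_i$-link. We obtain two facts.

- If a pair is not intact, then neither of its members lies in a link of its matroid.
- If both members are undecided and their values sum to less than one, then neither lies in a tight block of its matroid. We call such a pair *slack*.

For a live segment, the merged constraint says that

$$\sum_{t=1}^h\left(1-x_{e_{2t-1}}-x_{e_{2t}}\right)\ge1.$$

Every term is less than one, so at least two terms are positive. Thus each live segment has two disjoint slack pairs. A segment that is not live has a decided element. In either case the segment has a pair that is not intact.

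**Claim 8.** *Every strand has at most $7h$ elements.*

*Proof.* Let $e$ be an undecided element of a segment. Take the maximal interval of the segment that contains $e$ and in which all consecutive pairs are intact. This interval is not the whole segment, so it has at most $2h$ elements. One of its endpoints belongs to a pair that is not intact. That endpoint lies in at most one link, so it is an end of the strand.

Hence elements of segments occur only among the first $2h$ or last $2h$ elements of a path, and never on a cycle. The other elements of a strand are consecutive. Since Merge does not apply, there are at most $2h+1$ of them. The total is at most $6h+1\le7h$. ∎

We now bound the rank of the constraints that hold with equality at $x$. Fix and Split do not apply, so each nontrivial such constraint is either merged or is the constraint for an entire block. Blocks without undecided elements can be ignored.

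Give half a token to each *slot* $(e,i)\in F\times\{1,2\}$, so that there are $|F|$ tokens in all. Redistribute them as follows.

- A tight $H_i$-block with $p\geq 1$ undecided elements takes $1/p$ from the slot $(e,i)$ of each of them. By integrality, $p\ge2$.
- A live segment chooses two disjoint slack pairs. It takes $1/4$ from each of the four slots formed by a member of one of these pairs and the matroid of that pair.

Each tight hard block and each merged constraint receives one token. No slot is charged twice, because segments are disjoint and charge only slots outside tight blocks. A slot $(e,i)$ for which $e$ is not in an $H_i$-link retains at least $\min\{\frac12-\frac13,\frac12-\frac14\}=\frac16$.

A path has exactly two such slots, so it retains at least $1/3$ of a token. On a cycle, the $H_1$-links and the $H_2$-links have the same sum as vectors in $\mathbb R^F$. One of these constraints is therefore redundant, and its token can be reclaimed.

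By Claim 8 there are at least $|F|/(7h)$ strands. So the tight hard and merged constraints have rank at most

$$|F|-\frac{|F|}{21h}.$$

Since Drop does not apply, each active soft block has more than $42h$ undecided elements. The two soft matroids therefore have fewer than $|F|/(21h)$ active blocks in total. The rank of all tight constraints is then less than $|F|$, which is impossible at an extreme point. ∎

**Running time.** There are at most $|E|$ Fix steps, $4|E|$ Split steps, $2|E|$ Drop steps and $|E|$ Merge steps. The coefficients of (LP) involve only $k,h,\lambda_1,\lambda_2$ and ranks, so their size does not grow. Separation is submodular function minimization, and hence an extreme point can be found in polynomial time [GLS88]. The same tools compute the $\lambda_j$. To test for Split, we minimize the slack over the sets that contain $e$ and avoid $f$, for all distinct $e,f\in B$.

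**Performance guarantee.** Let $x^*$ and $u^*$ be the final values and loads. Hard blocks are never dropped, so Lemma 6 and repeated use of Lemma 5(ii) give $\mathbf 1_I\in P$. It remains to analyze $W$ and the soft constraints.

**Lemma 9.** *The set $W$ is independent in $H_1$ and in $H_2$.*

**Proof.** Fix $i$. Each $w\in W$ is an interior element of its segment. When the segment was created, $w$ therefore lay in an $H_i$-link $B_w$, whose other undecided element has an even index in the same segment. At that time $x_w>0$, so $r_{B_w}(\{w\})=1$.

The sets $B_w$ are pairwise disjoint. For two elements of one segment, they are distinct blocks of one partition. Now let $w$ belong to a later segment than $w'$, and suppose that $B_w$ meets $B_{w'}$. Blocks only split, so $B_w\subseteq B_{w'}$. Then $w$ was an undecided element of $B_{w'}$ when the segment of $w'$ was created. This puts $w$ in that segment, a contradiction.

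It follows that $W\cap B_w=\{w\}$. So $|W\cap T|\le r_B(T)$ holds for all $T\subseteq B$ whenever $B$ is one of the $B_w$. It also holds for every final block outside the sets $B_w$, since such a block avoids $W$. Together these blocks partition $E$. Undoing the splits that produced them, Lemma 5(ii) gives $|W\cap T|\le r_{H_i}(T)$ for all $T\subseteq E$. ∎

**Lemma 10.** *For $j=1,2$ we have $d_{N_j}(u^*)\le\lambda_j+42h$.*

**Proof.** By Lemma 5(ii), it suffices to show that $u^*(T)\le(\lambda_j+42h)\,r_B(T)$ for every final block $B$ of $N_j$ and every $T\subseteq B$. This is immediate if $B$ is active.

Otherwise let $u$ be the load vector at the moment $B$ was dropped, so that $u(T)\le\lambda_jr_B(T)$. The load of a decided element never changes. Hence we may assume that $T$ contained an undecided element $e$ at that moment. Fix did not apply then, so $u_e>0$, which forces $r_B(T)\ge r_B(\{e\})=1$. At most $42h$ loads in $B$ change afterwards, each by at most one. Therefore

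$$u^*(T)\le u(T)+42h\le(\lambda_j+42h)\,r_B(T).\qquad\blacksquare$$

**Proof of Theorem 3(a).** Coordinatewise we have $\mathbf 1_{E\setminus I}\le u^*+\frac2h\mathbf 1_W$. The result follows from Lemmas 9 and 10 and the subadditivity of density. ∎

**Proof of Theorem 3(b).** We make three changes to the algorithm.

1. The load is $u_e=x_e$ for $e\notin W$, and $u_e=x_e/\theta$ for $e\in W$.
2. A soft block carries a function $c_B$, initially $S\mapsto r_{N_j}(E)-r_{N_j}(E\setminus S)$. Its constraints are $u(S)\ge\lambda_jc_B(S)$, where now $\lambda_j=s_{N_j}(z)$. Split uses the same formulas with $c_B$ in place of $r_B$.
3. Merge chooses the segment so that its odd-indexed elements have value $\alpha\ge1/2$, and it fixes no element.

The functions $c_B$ are integral, nondecreasing and supermodular, with $c_B(\emptyset)=0$. So Lemma 5 holds for them with all inequalities reversed.

Merge preserves feasibility. Lowering the odd-indexed values by $1/h$ keeps them positive and satisfies the new merged constraint. No load decreases, because $(\alpha-1/h)/\theta\ge\alpha$ when $\alpha\ge1/2$.

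The proof of Lemma 7 uses only that each active soft block contributes at most one tight constraint. It therefore applies unchanged, as do the running time bound and the conclusion $\mathbf 1_I\in P$.

We may assume that $\mu:=\theta\lambda_j-42h\ge0$. Since $x\ge\theta u$ at all times, an active block satisfies $x(T)\ge\theta\lambda_jc_B(T)$ for all $T\subseteq B$. After the block is dropped, $x(T)$ falls by at most $42h$. Thus every final block satisfies $x^*(T)\ge\mu\,c_B(T)$ when $c_B(T)\ge1$, and trivially when $c_B(T)=0$. The reversed form of Lemma 5(ii) gives $s_{N_j}(I)\ge\mu$. ∎

## 3 Covering by Common Independent Sets

In this section we prove Theorem 1. Both matroids are loopless, since they can be covered by independent sets. The first lemma rounds many colors at once, given disjoint sets of candidates.

**Lemma 11.** *Let $J_1,\dots,J_q$ be disjoint subsets of $A\subseteq E$, and let $k\ge 1$ be an integer. Let $z\in[0,1]^A$ be a rational vector that vanishes outside $\bigcup_tJ_t$ and whose restriction to each $J_t$ has density at most $k$. Then one can find $k$-sparse sets $I_t\subseteq J_t$ with*

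$$d\Big(A\setminus\bigcup_tI_t\Big)\le d(\mathbf 1_A-z)+128\sqrt q.$$

**Proof.** Let $H_i$ be the direct sum of the restrictions $M_i|J_t$, with the other elements of $A$ added as loops. Let $N_i=M_i|A$ and $h=\lceil\sqrt q\,\rceil+2$, so that $\sqrt q\le h\le3\sqrt q$.

Apply Theorem 3(a) and put $I_t=I\cap J_t$. These sets are $k$-sparse. The set $W$ is a union of $q$ common independent sets of $M_1$ and $M_2$, so $d(W)\le q$. The additive error is at most $2q/h+42h\le128\sqrt q$. ∎

Next we construct the candidates. The point of the recursion is that we keep only one eighth of each candidate set, so only one eighth of the earlier error is passed on.

**Lemma 12.** *Let $q=16^j$ with $j\geq 0$, and let $k\ge1$ and $\rho\ge16qk$ be integers. If $d(A)\le\rho$, then one can find disjoint $k$-sparse sets $I_1,\dots,I_q\subseteq A$ with*

$$d\Big(A\setminus\bigcup_tI_t\Big)\le\rho-qk+256\sqrt q,$$

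*using fewer than $2q$ applications of Lemma 11.*

**Proof.** We use induction on $j$, for all $k$, $\rho$ and $A$ simultaneously.

For $j=0$, apply Lemma 11 with $J_1=A$ and $z=(k/\rho)\mathbf 1_A$. Here $d(z)\le k$ and $d(\mathbf 1_A-z)\le\rho-k$.

For $j\ge1$, apply the induction hypothesis sixteen times in succession with parameters $q/16$ and $8k$, each time to the elements not yet removed. After $a$ applications, the remaining set has density at most the integer

$$\rho_a=\rho-a\left(\tfrac12qk-64\sqrt q\right).$$

Every application is permitted, because for $a\le15$ we have

$$\rho_a\ge16qk-\tfrac{15}2qk\ge16\cdot\tfrac q{16}\cdot8k.$$

We obtain disjoint $8k$-sparse sets $J_1,\dots,J_q$. Their union $J$ satisfies $d(A\setminus J)\le\rho-8qk+1024\sqrt q$.

Let $z=\frac18\mathbf 1_J$. Its restriction to each $J_t$ has density at most $k$. Moreover $\mathbf 1_A-z=\frac78\mathbf 1_A+\frac18\mathbf 1_{A\setminus J}$, so

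$$d(\mathbf 1_A-z)\le\tfrac78\rho+\tfrac18\left(\rho-8qk+1024\sqrt q\right)=\rho-qk+128\sqrt q.$$

Lemma 11 adds another $128\sqrt q$, which gives the stated bound. The number of applications is $1+16+\dots+16^j<2q$. ∎

**Proof of Theorem 1.** We maintain the set $A$ of uncovered elements and an integer $\rho\ge d(A)$. Initially $A=E$ and $\rho=\chi$.

While $\rho\ge2^{26}$, let $q$ be the largest power of $16$ with $16q\le\rho$. Apply Lemma 12 with $k=1$, and output the $q$ common independent sets it returns. Remove them from $A$, and replace $\rho$ by $\rho-q+256\sqrt q$.

In each round $q>\rho/256\ge2^{18}$, so $256\sqrt q\le q/2$. Hence the new value of $\rho$ is at most $(1-1/512)\rho$. Since $q\le\rho$, the terms $256\sqrt q$ are dominated by a geometric series with sum $O(\sqrt\chi)$. Adding up the changes in $\rho$ shows that the number of sets output is

$$\sum q\ \le\ \chi+\sum256\sqrt q\ =\ \chi+O(\sqrt\chi).$$

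At the end $d(A)<2^{26}$. Partition $A$ into at most $2^{26}$ independent sets in each matroid, and take all pairwise intersections. This covers $A$ by a bounded number of further common independent sets. We may assume that $\chi\le|E|$, so the running time is polynomial. ∎

## 4 Packing Common Spanning Sets

In this section we prove Theorem 2. We now apply the rounding theorem to the set of elements that are left over. The hard matroids ensure that what is taken away is spanning, and the soft matroids preserve the strength of what remains.

**Lemma 13.** *Let $1\le k\le K$ and $\rho\ge1$ be integers. Let $J_1,\dots,J_q$ be disjoint $K$-strong subsets of $A\subseteq E$ with union $J$, and put $z=\mathbf 1_A-\frac kK\mathbf 1_J$. If $s(z)\ge\mu$, where $0\le\mu\le\rho$, then one can find $k$-strong sets $I_t\subseteq J_t$ with*

$$s\Big(A\setminus\bigcup_tI_t\Big)\ge\mu-128\sqrt\rho.$$

**Proof.** Consider the sets $Z\subseteq J_t$ for which $J_t\setminus Z$ contains $k$ disjoint bases of $M_i$. They are the independent sets of a matroid $H_{i,t}$, namely the dual of the $k$-fold union of $M_i|J_t$. Independence in $H_{i,t}$ can be tested in polynomial time.

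Partition $J_t$ into $K$ spanning sets of $M_i$. Removing any $k$ of them leaves an independent set of $H_{i,t}$. Averaging over all choices shows that $(1-k/K)\mathbf 1_{J_t}$ lies in the matroid polytope of $H_{i,t}$.

Let $H_i$ be the direct sum of the $H_{i,t}$, with the elements of $A\setminus J$ added as coloops and those of $E\setminus A$ as loops. Then $z(S)\le r_{H_i}(S)$ for all $S$. Apply Theorem 3(b) with its parameter $k$ set to one, with $N_i=M_i$, and with $h=\lceil\sqrt\rho\,\rceil+2$. We obtain a common independent set $Z\subseteq A$ of $H_1$ and $H_2$ with

$$s(Z)\ge(1-2/h)\mu-42h\ge\mu-128\sqrt\rho.$$

The sets $I_t=J_t\setminus Z$ are $k$-strong, and $A\setminus\bigcup_tI_t$ contains $Z$. ∎

The error in Lemma 13 depends on $\rho$ and not on $q$. We therefore use a recursion in which all levels contribute equally. This is the source of the logarithmic factors.

**Lemma 14.** *Let $q=2^j$ with $j\ge0$, and let $k,\rho,\Delta$ be positive integers with*

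$$\Delta\ge128\sqrt\rho\qquad\text{and}\qquad\rho\ge(j+1)(qk+j\Delta).$$

*If $s(A)\ge\rho$, then one can find disjoint $k$-strong sets $I_1,\dots,I_q\subseteq A$ with*

$$s\Big(A\setminus\bigcup_tI_t\Big)\ge\rho-qk-(j+1)\Delta,$$

*using fewer than $2q$ applications of Lemma 13.*

**Proof.** We use induction on $j$. For $j=0$, apply Lemma 13 with $J_1=A$, $K=\rho$ and $\mu=\rho-k$.

For $j\ge1$, let $\mu=\rho-qk-j\Delta$. Apply the induction hypothesis with parameters $q/2$ and $2k$, and the same $\Delta$. The remaining set has strength at least $\mu$. Since $j(qk+j\Delta)\le\mu\le\rho$, the hypothesis applies once more, to this set and with $\mu$ in place of $\rho$.

We obtain disjoint $2k$-strong sets $J_1,\dots,J_q$. Their union $J$ satisfies $s(A\setminus J)\ge\rho-2qk-2j\Delta$. By superadditivity, the vector

$$z=\mathbf 1_A-\tfrac12\mathbf 1_J=\tfrac12\mathbf 1_A+\tfrac12\mathbf 1_{A\setminus J}$$

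has strength at least $\mu$. Lemma 13 with $K=2k$ now gives the required sets, at a further loss of at most $\Delta$. The number of applications is $2q-1$. ∎

**Proof of Theorem 2.** We maintain the set $A$ of unused elements and an integer $\rho\le s(A)$. Initially $A=E$ and $\rho=\beta$.

While $\rho$ exceeds a sufficiently large absolute constant, let

$$\ell=\lfloor\log_2\rho\rfloor+1,\qquad\Delta=\lceil128\sqrt\rho\,\rceil,$$

and let $q=2^j$ be the largest power of two with $q\le\rho/(2\ell)$. Then $j+1\le\ell$. Hence $(j+1)q\le\rho/2$, and $(j+1)j\Delta\le\rho/2$ because $\rho$ is large. So Lemma 14 applies with $k=1$. Output the $q$ common spanning sets it returns, remove them from $A$, and replace $\rho$ by $\rho'=\rho-q-(j+1)\Delta\geq 0$.

Since $\rho-\rho'\ge q>\rho/(4\ell)$, the loss in this round is

$$(j+1)\Delta\ \le\ \frac{4\ell^2\Delta}{\rho}\,(\rho-\rho')\ =\ O(\log^2\beta)\cdot\frac{\rho-\rho'}{\sqrt\rho}\ \le\ O(\log^2\beta)\cdot\left(\sqrt\rho-\sqrt{\rho'}\right).$$

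These bounds telescope to $O(\sqrt\beta\log^2\beta)$. The final value of $\rho$ is bounded by a constant, so the number of sets output is $\beta-O(\sqrt\beta\log^2\beta)$. As $\beta\le|E|$, the running time is polynomial. ∎
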